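\documentclass[a4paper,10pt]{amsart}

\usepackage{amssymb,amsmath,amsfonts,amsthm,mathtools}
\usepackage[hmargin=2.5cm,vmargin=3.5cm]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rmk}[defn]{Remark}
\theoremstyle{plain}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lem}[defn]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ci}{\mathcal{C}^{\infty}}
\newcommand{\Cm}{\mathcal{C}^{\mathcal{M}}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\title[The failure of Spencer's conjecture in Denjoy-Carleman classes]
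{Approximate solutions of elliptic systems and the failure of Spencer's conjecture in every non-analytic Denjoy-Carleman class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider, near the origin of $\C^3$, the overdetermined system
\begin{equation*}
\partial_w^3\partial_{\bar w}^2u-\zeta(z\partial_z)^4\partial_wu+\bar w(z\partial_z)^5u+V(w,z)u=\omega,
\qquad \partial_{\bar z}u=\partial_{\bar\zeta}u=0,
\end{equation*}
where $\omega$ is a constant. It is elliptic and formally integrable for every smooth $V$ that is holomorphic in $z$.
We prove that every non-analytic Denjoy-Carleman class, quasianalytic or not, contains a function $V$ for which the system has no solution if $\omega=1$, and only the zero solution if $\omega=0$.
This disproves Spencer's conjecture on the local solvability of formally integrable elliptic systems.
We also give a smooth counterexample in $\R^4$ whose principal part has constant coefficients.
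\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be an open subset of a Euclidean space and let $D$ be a rectangular matrix of linear differential operators with coefficients in $\Ci(\Omega)$.
Suppose that $D$ is elliptic, that is, its principal symbol is injective at every non-zero real covector.
Suppose also that $D$ is formally integrable (Definition \ref{def:formal}), so that nothing obstructs the construction of formal power series solutions of $Du=0$.
Consider the following assertions:
\begin{enumerate}
\item[(S1)] If $f$ is smooth and $Du=f$ has a formal solution at every point of $\Omega$, then it has a smooth solution near every point of $\Omega$.
\item[(S2)] Every formal solution of $Du=0$ at a point agrees, up to any given finite order, with a smooth solution defined near that point.
\end{enumerate}
Assertion (S1) is the Poincar\'e lemma, in degree one, for the compatibility complex of $D$.
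The question of its validity goes back to the work of D. C. Spencer in the 1960s \cite{spencer}, and the statement that formally integrable elliptic systems are locally solvable is known as Spencer's conjecture.

The formal theory was developed by Spencer, D. Quillen \cite{quillen} and H. Goldschmidt \cite{goldschmidt}.
Both assertions are true when the coefficients are real-analytic, see \cite{goldschmidt} and \cite{spencer}.
For smooth coefficients, the examples of H. Lewy \cite{lewy} and L. Nirenberg \cite{nirenberg} show that ellipticity cannot be dropped.
For elliptic involutive systems of vector fields the conjecture holds, as a consequence of the Newlander-Nirenberg theorem \cite{nn}, see \cite{bch}.
Further cases were obtained through the $D$-Neumann problem, under a condition on the symbol called the $\delta$-estimate, see W. J. Sweeney \cite{sweeney} and B. MacKichan \cite{mackichan}.
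To our knowledge the general case has remained open; it is discussed in \cite{tarkhanov}, \cite{ns} and \cite{kl}.

The gap between formal and exact solutions also shapes the regularity theory of first-order nonlinear equations.
N. Hanges and F. Treves \cite{ht} treated the analytic case by applying the Cauchy-Kowalevski theorem to a vector field that depends holomorphically on auxiliary complex variables.
Outside the analytic class, exact solutions were replaced by approximate ones.
This was done by C. H. Asano \cite{asano} in $\Ci$, by R. F. Barostichi and G. Petronilho \cite{bp} in Gevrey classes, by Z. Adwan and G. Hoepfner \cite{ah} in strongly non-quasianalytic classes, and by N. Braun Rodrigues and A. V. da Silva Jr. \cite{bs} in all the regular Denjoy-Carleman classes of E. M. Dyn'kin \cite{dynkin}.
As pointed out in \cite{bs}, an approximate solution that stays in a quasianalytic class is already exact.
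It is natural to ask whether quasianalyticity, or ellipticity, or both together, can take the place of analyticity in producing exact solutions.

We show that they cannot.
As in \cite{bs}, we work with an operator that is ultradifferentiable in the real variables and holomorphic in the auxiliary ones.
On $\C^3$, with coordinates $(w,z,\zeta)$, let
\begin{equation}\label{eq:L}
L=\partial_w^3\partial_{\bar w}^2-\zeta(z\partial_z)^4\partial_w+\bar w(z\partial_z)^5+V(w,z),
\end{equation}
where $V$ is smooth and holomorphic in $z$.
The commuting operators $L$, $\partial_{\bar z}$, $\partial_{\bar\zeta}$ form a formally integrable elliptic system, with an infinite-dimensional space of formal solutions at each point.
Our main result says that in every non-analytic Denjoy-Carleman class there are arbitrarily small $V$ such that, for germs at the origin and constants $\omega$,
\begin{equation*}
Lu=\omega,\quad \partial_{\bar z}u=\partial_{\bar\zeta}u=0\qquad\Longrightarrow\qquad u=0.
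\end{equation*}
Thus both (S1) and (S2) are false, and the analytic class is the only Denjoy-Carleman class in which they hold.

The idea is as follows.
Since $u$ is holomorphic in $z$, terms containing $z\partial_z$ do not affect ellipticity.
On the $k$-th Taylor coefficient of $u$, however, $z\partial_z$ acts as the large parameter $k$.
So a local problem for the system contains infinitely many problems on one fixed disc of the $w$-plane, all of which must be solved with bounds $e^{Ck}$.
For $\zeta=\epsilon$ we construct approximate solutions of the transposed equation of size about $\exp(-k|w|^2/2\epsilon)$, and these contradict such bounds when $\epsilon$ is small.
They are glued from exact solutions on finitely many thin annuli.
The gluing changes $V$ by a function of size $e^{-ck}$ and frequency $O(k)$, and such a function is small in every class larger than the analytic one.

Gluing solutions where one of them dominates is the method of A. Pli\'s \cite{plis} and P. Cohen for non-uniqueness in the Cauchy problem, see \cite[Section 13.6]{hormander}.
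Our use of Baire's theorem follows Lewy \cite{lewy} and H. Jacobowitz and F. Treves \cite{jt}.

Section \ref{sec:denjoy} introduces the classes and proves an approximation lemma.
Section \ref{sec:approx} constructs the approximate solutions, Theorem \ref{thm:approx}.
In Section \ref{sec:systems} we deduce the main result, Theorem \ref{thm:main}.
In Section \ref{sec:constant} we combine the operator $z\partial_z$ with an example of Pli\'s to show that, for smooth coefficients, (S1) fails even when the principal part is constant, Theorem \ref{thm:constant}.

\section{Denjoy-Carleman classes}\label{sec:denjoy}

Let $\M=(M_j)_{j=0}^\infty$ be a sequence of positive numbers and put $m_j=M_j/j!$. We always assume:
\begin{enumerate}
\item[a)] $m_0=m_1=1$;
\item[b)] $m_j^2\leq m_{j-1}m_{j+1}$ for $j\geq1$.
\end{enumerate}
A smooth function $f$ is of class $\Cm$ if on each compact set $|\partial^\alpha f|\leq C^{|\alpha|+1}M_{|\alpha|}$ for some $C$ and all $\alpha$.
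By a) and b), both $m_j$ and $m_j^{1/j}$ are non-decreasing.
If the latter sequence is bounded, $\Cm$ is the analytic class.
Except in Corollary \ref{cor:dichotomy}, we assume the opposite:
\begin{enumerate}
\item[c)] $m_j^{1/j}\to\infty$.
\end{enumerate}
All the regular classes of \cite{dynkin} and \cite{bs} satisfy a)--c).
By c), for each $\eta>0$ there is $C_\eta$ with $1/m_j\leq C_\eta\eta^j$ for all $j$. Hence
\begin{equation}\label{eq:subexp}
\sup_{j}\frac{\Lambda^j}{M_j}\leq C_\eta e^{\eta\Lambda},\qquad \Lambda>0.
\end{equation}

We write $w=x_1+ix_2$, $\Delta_r$ for the open disc of radius $r$ about $0\in\C$, and $\Delta=\Delta_1$.
The smooth functions $V(w,z)$ on $\Delta\times\Delta$ that are holomorphic in $z$ and have finite norm
\[
\|V\|=\sup_{\alpha\in\Z_+^2}\ \sup_{\Delta\times\Delta}\frac{|\partial_x^\alpha V|}{M_{|\alpha|}}
\]
form a Banach space.

\begin{defn}
We denote by $\B$ the closure, in this space, of the polynomials in $(x_1,x_2,z)$.
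\end{defn}

\begin{rmk}\label{rmk:B}
The elements of $\B$ are of class $\Cm$ in all variables, by Cauchy's inequalities in $z$ and the inequality $M_i\,j!\leq M_{i+j}$.
If $W$ is holomorphic for $(x_1,x_2,z)\in\C^2\times\Delta_r$, with $r>1$, then $\|W\|$ is at most the supremum of $|W|$ on $\{|x_1|,|x_2|\leq2,\ |z|\leq1\}$, because $\alpha!\leq M_{|\alpha|}$.
Applying this to the tails of the Taylor series, we see that $W\in\B$.
\end{rmk}

The next lemma will allow us to use cutoff functions even when $\Cm$ is quasianalytic.

\begin{lem}\label{lem:band}
Let $c,\kappa>0$ and let $A$ be a positive integer.
For $k$ in an unbounded set of positive integers, let $\widetilde W_k\in\Ci(\C\times\Delta_{r_k})$, with $r_k>1$, be holomorphic in $z$ and vanish for $w$ outside a compact subset of $\Delta$. Suppose that
\begin{equation}\label{eq:Wtilde}
|\partial_x^\alpha\widetilde W_k|\leq e^{-ck}\kappa^{-|\alpha|}\alpha!,\qquad |\alpha|\leq Ak,\quad |z|\leq1.
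\end{equation}
Then there are $W_k\in\B$ such that $\|W_k\|\to0$ and $\sup_{\Delta\times\Delta}|W_k-\widetilde W_k|=O(k^2e^{-Ak})$.
\end{lem}

\begin{proof}
Put $N=Ak$, which we may assume is at least $3$, and $\Lambda=eN/\kappa$. Write $|\xi|=\max(|\xi_1|,|\xi_2|)$.
For $|z|\leq1$, the Fourier transform $G_k(\xi,z)$ of $\widetilde W_k$ with respect to $x$ satisfies
\[
|G_k(\xi,z)|\leq\pi e^{-ck}\min\left\{1,\left(\frac{N}{\kappa|\xi|}\right)^N\right\}.
\]
Define
\[
W_k=(2\pi)^{-2}\int_{|\xi|\leq\Lambda}e^{ix\cdot\xi}G_k(\xi,z)\dd\xi .
\]
Then $W_k\in\B$ by Remark \ref{rmk:B}, and
\[
|W_k-\widetilde W_k|\leq e^{-N}\int_{|\xi|>\Lambda}(\Lambda/|\xi|)^N\dd\xi\leq8\Lambda^2e^{-N}.
\]
Moreover $|\partial_x^\alpha W_k|\leq\Lambda^{|\alpha|+2}e^{-ck}$, so $\|W_k\|\leq C_\eta\Lambda^2e^{\eta\Lambda-ck}$ by \eqref{eq:subexp}.
Since $\Lambda$ is a fixed multiple of $k$, this tends to zero if $\eta$ is small.
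\end{proof}

\section{Approximate solutions for the transposed operator}\label{sec:approx}

Throughout this section $\epsilon>0$ is a fixed rational number and $V$ is a fixed polynomial in $(w,\bar w,z)$. With $E=z\partial_z$, we set
\begin{align*}
P_\epsilon&=\partial_w^3\partial_{\bar w}^2-\epsilon E^4\partial_w+\bar wE^5,\\
Q_k&=\partial_w^3\partial_{\bar w}^2-\epsilon(k-E)^4\partial_w-\bar w(k-E)^5.
\end{align*}
Let $[g]_k$ denote the coefficient of $z^k$ in a power series $g$. Since $[(Eu)v]_k=[u\,(k-E)v]_k$, integration by parts gives
\begin{equation}\label{eq:transpose}
\int[(P_\epsilon u)v]_k\dd x=-\int[u\,Q_kv]_k\dd x
\end{equation}
for power series $u$ and $v$ in $z$ whose coefficients are, respectively, distributions and test functions of $w$.

We first need exact solutions of WKB type on domains that do not depend on the large parameter.
The estimate of the formal solution below is the usual one for analytic symbols, compare \cite[Section 9]{sjostrand}.

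\begin{lem}\label{lem:wkb}
Let $K\subset\C^d$ be compact. Let $T_1,\dots,T_m$ be differential operators with holomorphic coefficients near $\{0\}\times K\subset\C_t\times\C^d_x$, with $T_j$ of order at most $j$.
Suppose that the coefficient of $\partial_t$ in $T_1$ and the coefficient of $\partial_t^m$ in $T_m$ have no zeros on $\{0\}\times K$.
Then there is a neighborhood $U$ of $\{0\}\times K$ and, for every sufficiently large real $k$, a holomorphic function $a_k$ on $U$ such that
\[
\sum_{j=1}^mk^{m-j}T_ja_k=0,\qquad |a_k-1|\leq\frac12.
\]
\end{lem}

\begin{proof}
Put $b_\nu=0$ for $\nu<0$, and define $b_0,b_1,\dots$ by
\[
T_1b_\nu=-\sum_{j=2}^mT_jb_{\nu+1-j},\qquad b_0|_{t=0}=1,\qquad b_\nu|_{t=0}=0\quad(\nu\geq1).
\]
We claim that these functions are holomorphic on one neighborhood of $\{0\}\times K$, and that for some constant $A$ they satisfy there
\begin{equation}\label{eq:bnu}
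|b_\nu|\leq(A\nu)^\nu,\qquad\nu\geq1.
\end{equation}
By uniqueness and compactness it suffices to prove this near each point of $\{0\}\times K$.
After straightening the vector field in $T_1$ and conjugating all the $T_j$ by $b_0$, we may assume that the point is the origin, $T_1=\partial_t$ and $b_0=1$.
Let $\varrho=r-|t|-\max_i|x_i|$, with $r\leq1$ small. On the set $\{\varrho>0\}$ put $\Gamma_0=1$ and $\Gamma_p=(p/\varrho)^p$, so that $\Gamma_p\leq\Gamma_{p+1}$.
Let $g$ be holomorphic with $|g|\leq\Gamma_p$.
Cauchy's inequality on discs of radius $\varrho/(p+1)$ bounds each first derivative of $g$ by $\Gamma_{p+1}$.
If $p\geq2$, integration along a segment gives
\[
\left|\int_0^tg(t',x)\dd t'\right|\leq\frac{p^p}{p-1}\varrho^{1-p}\leq4\Gamma_{p-1}.
\]
Suppose that $\nu\geq1$, $A\geq1$ and $|b_\mu|\leq A^\mu\Gamma_\mu$ for $0\leq\mu<\nu$.
Then $|\partial_tb_\nu|\leq CA^{\nu-1}\Gamma_{\nu+1}$, with $C$ depending only on the operators. Hence $|b_\nu|\leq4CA^{\nu-1}\Gamma_\nu$, and the induction closes if $A\geq4C$.
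Restricting to $\{\varrho>r/2\}$ and enlarging $A$, we obtain \eqref{eq:bnu}.

Let $n$ be the integer part of $k/(eA)$ and let $b=\sum_{\nu=0}^nk^{-\nu}b_\nu$.
For $1\leq\nu\leq n$ we have
\[
k^{-\nu}|b_\nu|\leq(A\nu/k)e^{1-\nu}\leq e^{-\nu},
\]
so $b=b_0+O(1/k)$.
In $g_k=\sum_jk^{m-j}T_jb$, the terms $k^{m-j-\nu}T_jb_\nu$ with $j+\nu\leq n+1$ cancel. The remaining ones have $\nu>n+1-m$.
Thus $g_k=O(e^{-2ck})$ on a smaller fixed neighborhood, for some $c>0$.

To remove $g_k$, introduce a complex variable $\sigma$ and the operator $T=\sum_j\partial_\sigma^{m-j}T_j$.
It has order $m$ and does not depend on $k$, and $\{t=0\}$ is non-characteristic for it.
For $|\sigma|<c$ we have $e^{k\sigma}g_k=O(e^{-ck})$.
In the linear Cauchy-Kowalevski theorem with zero Cauchy data \cite[Theorem 9.4.5]{hormander}, the solution exists on a neighborhood that depends only on the operator and on the domain of the right-hand side, and it is bounded by a constant times the supremum of the right-hand side.
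So $TG=e^{k\sigma}g_k$ has a solution $G=O(e^{-ck})$ with zero Cauchy data, on a fixed neighborhood of $\{t=\sigma=0,\ x\in K\}$.
By uniqueness $(\partial_\sigma-k)G=0$.
Therefore $a_k=b-G|_{\sigma=0}$ solves the equation, and $a_k=b_0+O(1/k)$.
It remains to choose $U$ so small that $|b_0-1|\leq1/4$ on $U$.
\end{proof}

We complexify the $w$-plane by replacing $\bar w$ with an independent variable $y$; the real points are those with $y=\bar w$. Fix $R>1$.

\begin{defn}
Let $J\subset[0,\infty)$ be a compact interval.
A \emph{mode} over $J$ is a sequence of solutions of $(Q_k-V)h=0$, defined for all large multiples $k$ of some positive integer, of the form
\[
h=w^{-nk}e^{kF(wy)}a_k(w,y,z).
\]
Here $n\geq0$ is rational, with $n=0$ if $0\in J$, and $F$ is real-valued and analytic near $J$.
The $a_k$ are holomorphic and satisfy $|a_k-1|\leq1/2$ on a complex neighborhood, independent of $k$, of $\{y=\bar w,\ |w|^2\in J,\ |z|\leq R\}$.
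The \emph{profile} of the mode is $\varphi(s)=F(s)-\frac n2\log s$.
\end{defn}

At real points $|h|$ is comparable to $e^{k\varphi(|w|^2)}$. Multiplying a mode by $e^{kc}$ adds the real constant $c$ to its profile.

\begin{lem}\label{lem:modes}
The following modes exist.
\begin{enumerate}
\item A mode over some interval $[0,s_0]$, $s_0>0$, whose profile satisfies $\varphi_0(0)=0$ and $\varphi_0'<-1/(2\epsilon)$.
\item Given $0<\tau_0<1$, for some $\delta_0\in(0,\tau_0)$ and every rational $\tau\in[\tau_0,1]$, a mode over $[\tau-\delta_0,\tau+\delta_0]$ whose profile satisfies
\[
\varphi_\tau(s)\leq-\frac{s}{2\epsilon},
\]
with equality if and only if $s=\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $s=wy$, $\Phi=-n\log w+F(s)$ and $p=F'(s)$. Then $\Phi_w=(sp-n)/w$ and $\Phi_y=wp$.
Conjugation by $e^{k\Phi}$ replaces $\partial_w$ and $\partial_y$ by $\partial_w+k\Phi_w$ and $\partial_y+k\Phi_y$. Hence
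\[
e^{-k\Phi}(Q_k-V)e^{k\Phi}=k^5\big(\Phi_w^3\Phi_y^2-\epsilon\Phi_w-y\big)+\sum_{j=1}^5k^{5-j}T_j,
\]
where $T_j$ has order at most $j$ and single-valued holomorphic coefficients.
We choose $F$ so that the coefficient of $k^5$ vanishes.
Let $t$ be a coordinate function that does not depend on $z$.
At points where $\Phi_y=0$, the coefficients of $\partial_t$ in $T_1$ and of $\partial_t^5$ in $T_5$ are
\begin{equation}\label{eq:nonchar}
-\epsilon\,\partial_wt\qquad\text{and}\qquad(\partial_wt)^3(\partial_yt)^2.
\end{equation}

(1) For $n=0$ the coefficient of $k^5$ is $y(s^2p^5-\epsilon p-1)$.
The implicit function theorem gives a real-analytic root $p(s)$ with $p(0)=-1/\epsilon$. Let $F$ be its primitive with $F(0)=0$.
We use the coordinates $t=w+y$ and $(w,z)$, and the set $K=\{w=0,\ |z|\leq R\}$.
By \eqref{eq:nonchar}, Lemma \ref{lem:wkb} applies and gives the mode.

(2) Take $n=\tau/\epsilon$. The coefficient of $k^5$, multiplied by $w$, is
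\[
(sp-\tau/\epsilon)^3p^2-\epsilon sp+\tau-s.
\]
It vanishes at $s=\tau$, $p=0$, where its derivatives in $p$ and $s$ are $-\epsilon\tau$ and $-1$.
So it has a root $p(\tau,s)$, holomorphic near $\{s=\tau\in[\tau_0,1]\}$ and real at real arguments, with
\[
p=-\frac{s-\tau}{\epsilon\tau}+O(|s-\tau|^2).
\]
Let $F(s)=\int_\tau^sp(\tau,s')\dd s'+\frac{\tau}{2\epsilon}(\log\tau-1)$.
We regard $\tau$ as an additional complex variable. We use the coordinates $t=wy-\tau$ and $(w,z,\tau)$, and the set
\[
K=\{|w|^2=\tau\in[\tau_0,1],\ |z|\leq R\}.
\]
On $\{0\}\times K$ we have $\Phi_y=0$, and the quantities \eqref{eq:nonchar} are $-\epsilon y$ and $y^3w^2$, which do not vanish.
Lemma \ref{lem:wkb} therefore gives amplitudes $a_k$ for $|s-\tau|\leq\delta_0$, with $\delta_0$ independent of $\tau$.
For rational $\tau$ we restrict $k$ so that $nk$ is an integer.
Finally $\varphi_\tau'(s)=p-\tau/(2\epsilon s)$, so
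\[
\varphi_\tau(s)=-\frac{s}{2\epsilon}-\frac{(s-\tau)^2}{4\epsilon\tau}+O(|s-\tau|^3)
\]
uniformly for $\tau\in[\tau_0,1]$. The inequality follows after decreasing $\delta_0$.
\end{proof}

The profiles in (2) touch the line $-s/(2\epsilon)$ from below at different points.
So each mode dominates its neighbors somewhere, and we can cut the neighbors off there.

\begin{thm}\label{thm:approx}
Let $0<\rho<1$ and $\beta=\rho^2/(8\epsilon)$. Let $B\subset\Delta_{\rho/2}$ be an open disc and let $l\in\Z_+$.
There is a constant $C$ and, for $k$ in an unbounded set of integers $k\geq l$, there are
\begin{enumerate}
\item $W_k\in\B$, with $\|W_k\|\to0$;
\item $\theta_k\in\Ci_c(B)$, with $\theta_k\geq0$ and $\int\theta_k\dd x\geq1/C$;
\item $v_k\in\Ci(\Delta_\rho\times\Delta)$, holomorphic in $z$ and vanishing for $w$ outside a compact subset of $\Delta_\rho$,
\end{enumerate}
such that on $\Delta_\rho\times\Delta$
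\begin{equation}\label{eq:approx}
\big|(Q_k-V-W_k)v_k-e^{-\beta k}\theta_k(w)z^{k-l}\big|+\big|[v_k]_k\big|\leq Ce^{-2\beta k}.
\end{equation}
\end{thm}

\begin{proof}
All constants below are independent of $k$.

\emph{Choice of the modes.}
We apply Lemma \ref{lem:modes} with $R=e^{3\beta}$.
The set $\{|w|^2:w\in B\}$ contains a compact interval $J_B\subset(0,\rho^2/4)$ of positive length.
Choose a rational $\tau_0>0$ so small that $2\tau_0\leq s_0$, $\tau_0<\min J_B$ and
\[
c_0:=-\frac{\tau_0}{2\epsilon}-\varphi_0(\tau_0)\leq\beta.
\]
Next choose a rational $\delta>0$ smaller than $\delta_0/2$, $\rho^2/8$ and the length of $J_B$.
Put $\tau_i=\tau_0+i\delta$, and let $I$ be the least index with $\tau_I\geq\rho^2/2$.
Then $\tau_{I+2}<\rho^2$, and $\tau_{i_*}\in J_B$ for some $0<i_*<I$.

Let $h_0$ be the mode with profile $\psi_0=\varphi_0+c_0$. For $1\leq i\leq I$ let $h_i$ be the mode with profile $\psi_i=\varphi_{\tau_i}$.
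We let $k$ run through the integers for which all of them are defined.
By Lemma \ref{lem:modes}, all the profiles are at most $\beta$, and
\begin{equation}\label{eq:dominate}
\psi_j(\tau_i)<\psi_i(\tau_i)=-\frac{\tau_i}{2\epsilon},\qquad 0\leq i,j\leq I,\quad|i-j|=1.
\end{equation}
For $j=0$ this uses $\varphi_0'<-1/(2\epsilon)$. We also have $\psi_{i_*}(\tau_{i_*})>-\beta$.

Let $X_i=\{w:\big||w|^2-\tau_i\big|\leq\gamma\}$ for $0\leq i\leq I+1$, where $0<\gamma<\delta/2$.
By \eqref{eq:dominate} and continuity, we can fix $\gamma$ and $c>0$ so that, for $i\leq I$,
\begin{equation}\label{eq:ratios}
\frac{h_j}{h_i}=O(e^{-3ck})\quad\text{if }|i-j|=1,\qquad\frac{e^{-\beta k}}{h_i}=O(e^{-3ck})\quad\text{if }i=i_*,
\end{equation}
on a fixed complex neighborhood of $X_i\times\overline\Delta$.
By Cauchy's inequalities for the amplitudes, any fixed derivative of $h_j$, divided by $h_j$, is bounded by a power of $k$ on a slightly smaller neighborhood.

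\emph{Gluing.}
Fix an integer $A>3\beta$ and put $N=Ak$.
For $0\leq i\leq I$ choose a cutoff function $\chi_i(w)$, with values in $[0,1]$, such that
\[
\operatorname{supp}\chi_i\subset\{\tau_{i-1}\leq|w|^2\leq\tau_{i+1}\},\qquad
\chi_i=1\ \text{ on }\ \{\tau_{i-1}+\gamma/2\leq|w|^2\leq\tau_{i+1}-\gamma/2\}.
\]
For $i=0$ the lower bounds on $|w|^2$ are omitted.
Fix a closed disc in the interior of $B\cap X_{i_*}$. Choose $\theta_k$ supported in it, with values in $[0,1]$, and equal to $1$ on the concentric disc of half the radius.
We take Ehrenpreis cutoff functions \cite[Theorem 1.4.2]{hormander}, which depend on $N$ and satisfy
\begin{equation}\label{eq:cutoff}
|\partial_x^\alpha\chi_i|,\ |\partial_x^\alpha\theta_k|\leq(C_1N)^{|\alpha|},\qquad|\alpha|\leq N+5.
\end{equation}
Define $v_k=\sum_{i=0}^I\chi_ih_i$.
Then $v_k=O(e^{\beta k})$ for $|z|\leq R$, so $[v_k]_k=O(e^{\beta k}R^{-k})=O(e^{-2\beta k})$.

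The modes are exact solutions, so
\[
g:=(Q_k-V)v_k-e^{-\beta k}\theta_kz^{k-l}=\sum_{j=0}^I[Q_k,\chi_j]h_j-e^{-\beta k}\theta_kz^{k-l}.
\]
The support of $g$ in $w$ is contained in the interior of $X_0\cup\dots\cup X_{I+1}$.
On $X_{I+1}$ only $h_I$ contributes, and there $\psi_I(|w|^2)\leq-(\rho^2+\delta)/(4\epsilon)<-2\beta$. Thus
\begin{equation}\label{eq:outer}
g=O(e^{-2\beta k})\qquad\text{on }X_{I+1}\times\overline\Delta.
\end{equation}

\emph{Division.}
Let $0\leq i\leq I$. For $\kappa>0$ define
\[
|f|_i=\sum_{|\alpha|\leq N}\frac{\kappa^{|\alpha|}}{\alpha!}\sup_{X_i\times\overline\Delta}|\partial_x^\alpha f|.
\]
By Leibniz' rule this norm is submultiplicative, and $|z^{k-l}|_i=1$.
We fix $\kappa$ so small that two conditions hold.
First, $2C_1\kappa A<c$.
Second, a function that is holomorphic on the neighborhood chosen after \eqref{eq:ratios} has norm at most four times its supremum there; Cauchy's inequalities make this possible.
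By \eqref{eq:cutoff}, for large $k$ the cutoff functions and their derivatives of order at most five have norm at most
\[
(C_1N)^5e^{2C_1\kappa N}\leq e^{ck}.
\]

On $X_i$ we have $v_k=h_i+\sum_{|j-i|=1}\chi_jh_j$.
Each term of $v_k/h_i-1$ and of $g/h_i$ is, apart from a possible factor $z^{k-l}$, a product of two factors.
One is a derivative of order at most five of a cutoff function. The other is holomorphic and $O(k^Ce^{-3ck})$, by \eqref{eq:ratios}. Hence
\[
|v_k/h_i-1|_i+|g/h_i|_i=O(k^Ce^{-2ck}).
\]
For large $k$ it follows that $v_k$ has no zeros on $X_i\times\overline\Delta$, and therefore none on $X_i\times\Delta_{r_k}$ for some $r_k>1$.
The Neumann series gives $|h_i/v_k|_i\leq2$, so $|g/v_k|_i\leq e^{-ck}$.

Let $\widetilde W_k=g/v_k$ for $w\in X_0\cup\dots\cup X_I$, and $\widetilde W_k=0$ elsewhere.
This function is smooth, holomorphic in $z$, and satisfies \eqref{eq:Wtilde}. Let $W_k$ be given by Lemma \ref{lem:band}. Then
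\[
(Q_k-V-W_k)v_k-e^{-\beta k}\theta_kz^{k-l}=(g-\widetilde W_kv_k)+(\widetilde W_k-W_k)v_k.
\]
The first term on the right vanishes for $w\notin X_{I+1}$ and is estimated by \eqref{eq:outer}.
The second is $O(k^2e^{(\beta-A)k})=O(e^{-2\beta k})$. This proves \eqref{eq:approx}.
\end{proof}

\section{Elliptic systems}\label{sec:systems}

We recall the formal notions from \cite{goldschmidt} and \cite{spencer}.

\begin{defn}\label{def:formal}
Let $D$ be an operator of order $m$. For $n\geq0$, let $\mathcal R_{m+n}$ be the set of jets of order $m+n$, at arbitrary points, of functions $u$ such that the jet of order $n$ of $Du$ vanishes at that point.
The operator is \emph{formally integrable} if every $\mathcal R_{m+n}$ is a smooth vector bundle and every projection $\mathcal R_{m+n+1}\to\mathcal R_{m+n}$ is onto.
\end{defn}

If $Du=f$ has a formal solution at every point, then $D'f=0$ for every differential operator $D'$ with $D'D=0$.
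In other words, such an $f$ satisfies all compatibility conditions.

\begin{lem}\label{lem:formal}
Let $L$ be a scalar operator of order $m\geq1$ on an open subset of $\R^2_x\times\C^d_z$ that involves only the derivatives $\partial_{x_i}$ and $\partial_{z_j}$. Suppose that its coefficients are smooth and holomorphic in $z$, and that its principal symbol does not vanish at any non-zero real covector $\xi_1\mathrm{d}x_1+\xi_2\mathrm{d}x_2$.
Write the system $L$, $\partial_{\bar z_1},\dots,\partial_{\bar z_d}$ as the operator of order $m$
\[
D_Lu=\Big(Lu,\ \big(\partial^\alpha\partial_{\bar z_j}u\big)_{|\alpha|\leq m-1,\ 1\leq j\leq d}\Big),
\]
where $\partial^\alpha$ runs over derivatives in all real variables.
Then $D_L$ is elliptic and formally integrable.
If $f$ is smooth and holomorphic in $z$, then $D_Lu=(f,0)$ has formal solutions at every point. Their Taylor coefficients in $(x,z)$ of order less than $m$ in $x_1$ can be prescribed arbitrarily.
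\end{lem}

\begin{proof}
If a real covector has a non-zero component along $\C^d$, then the symbol of some $\partial^\alpha\partial_{\bar z_j}$ with $|\alpha|=m-1$ does not vanish on it.
At the other non-zero real covectors the symbol of $L$ does not vanish. So $D_L$ is elliptic.

Consider the equation $D_Lu=(f,0)$ up to order $n$ at a point.
The second group of components says that every derivative of $u$ of order at most $m+n$ that contains some $\partial_{\bar z_j}$ vanishes.
Since $L$ commutes with the $\partial_{\bar z_j}$, the only remaining conditions are $\partial^\gamma(Lu-f)=0$, where $\partial^\gamma$ is a derivative in $(x,z)$ and $|\gamma|\leq n$.
The coefficient of $\partial_{x_1}^m$ in $L$ is non-zero.
So the condition with index $\gamma$ expresses $\partial^\gamma\partial_{x_1}^mu$, with smooth coefficients, through $\partial^\gamma f$ and derivatives of $u$ of order at most $|\gamma|+m$ that have lower order in $x_1$.
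By induction on the order in $x_1$, the derivatives of order less than $m$ in $x_1$ are free and determine the others.
They trivialize all the $\mathcal R_{m+n}$ compatibly with the projections, and the lemma follows.
\end{proof}

\begin{lem}\label{lem:baire}
There is a dense $G_\delta$ set $\G\subset\B$ with the following property.
Let $V\in\G$, and let $\rho\in(0,1)$ and $\epsilon>0$ be rational numbers with
\begin{equation}\label{eq:small}
e^{-\rho^2/(8\epsilon)}<\rho.
\end{equation}
If $u\in\Ci(\Delta_\rho\times\Delta_\rho)$ is bounded and holomorphic in $z$, and $(P_\epsilon+V)u$ is constant, then $u=0$ on $\Delta_{\rho/2}\times\Delta_\rho$.
\end{lem}

\begin{proof}
Fix such $\rho$ and $\epsilon$, an open disc $B\subset\Delta_{\rho/2}$ with rational center and radius, $l\in\Z_+$, and a rational $\eta>0$.
Let $\F$ be the set of $V\in\B$ for which there are a constant $\omega$ with $|\omega|\leq1$ and a series $u=\sum_{j\geq0}u_j(w)z^j$ such that
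\begin{equation}\label{eq:F}
\|u_j\|_{L^\infty(\Delta_\rho)}\leq\rho^{-j},\qquad\Re u_l\geq\eta\ \text{ a.e. on }B,\qquad(P_\epsilon+V)u=\omega.
\end{equation}
The equation is understood coefficient by coefficient, in the sense of distributions on $\Delta_\rho$.

The set $\F$ is closed.
Indeed, if a sequence in $\F$ converges in $\B$, then each of its Taylor coefficients in $z$ converges uniformly.
Along a subsequence the corresponding constants $\omega$ converge, and each $u_j$ converges in the weak-$*$ topology.
Every coefficient of the equation involves only finitely many $u_j$, so \eqref{eq:F} passes to the limit.

Suppose that $\F$ has an interior point. Then it has one that is a polynomial $V$.
Apply Theorem \ref{thm:approx} to $V$.
For large $k$ we have $V+W_k\in\F$. Let $u$ and $\omega$, which depend on $k$, be as in \eqref{eq:F} for $V+W_k$. Write
\[
(Q_k-V-W_k)v_k=e^{-\beta k}\theta_kz^{k-l}+e_k.
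\]
By \eqref{eq:transpose},
\[
-\omega\int[v_k]_k\dd x=\int[u\,(Q_k-V-W_k)v_k]_k\dd x=e^{-\beta k}\int\theta_ku_l\dd x+\int[ue_k]_k\dd x.
\]
By \eqref{eq:approx}, all Taylor coefficients of $e_k$ are bounded by $Ce^{-2\beta k}$. Hence $|[ue_k]_k|\leq C(k+1)\rho^{-k}e^{-2\beta k}$.
Using also the bound for $[v_k]_k$, we obtain
\[
\frac{\eta}{C}\leq\Re\int\theta_ku_l\dd x\leq C'(k+1)\left(\frac{e^{-\beta}}{\rho}\right)^k.
\]
The right-hand side tends to zero by \eqref{eq:small}. This contradiction shows that $\F$ is nowhere dense.

There are countably many sets $\F$. By Baire's theorem the complement $\G$ of their union is a dense $G_\delta$.
Let $V\in\G$ and let $u$ be as in the statement. Suppose that some Taylor coefficient $u_l$ is non-zero at a point of $\Delta_{\rho/2}$.
After multiplying $u$ by a small complex constant, $u_l$ is positive at that point, $|u|\leq1$ and $|(P_\epsilon+V)u|\leq1$.
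By Cauchy's inequalities and the continuity of $u_l$, \eqref{eq:F} then holds for some $B$ and $\eta$. This is impossible for $V\in\G$.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{thm:main}
Let $\M$ satisfy a)--c), let $V$ belong to the dense $G_\delta$ set $\G\subset\B$, and let $L$ be the operator \eqref{eq:L} on $\Delta\times\Delta\times\C$.
Then $D_L$ is a formally integrable elliptic operator with coefficients of class $\Cm$, and:
\begin{enumerate}
\item The system
\[
Lu=1,\qquad\partial_{\bar z}u=\partial_{\bar\zeta}u=0
\]
has formal solutions at every point, but no distribution solution in any neighborhood of the origin.
\item The system
\[
Lu=0,\qquad\partial_{\bar z}u=\partial_{\bar\zeta}u=0
\]
has an infinite-dimensional space of formal solutions at every point, but its only germ of distribution solution at the origin is zero.
\end{enumerate}
\end{thm}

\begin{proof}
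Ellipticity and the formal statements follow from Lemma \ref{lem:formal}. The regularity of the coefficients follows from Remark \ref{rmk:B}.

Let $u$ be a distribution near the origin with $D_Lu=(\omega,0)$, where $\omega$ is constant.
By ellipticity $u$ is smooth, and it is holomorphic in $(z,\zeta)$.
Choose a rational $\rho\in(0,1)$ such that $u$ is defined near the closure of $\Delta_\rho\times\Delta_\rho\times\Delta_\rho$.
Every sufficiently small rational $\epsilon\in(0,\rho)$ satisfies \eqref{eq:small}.
Since $L$ contains no derivative in $\zeta$, we have
\[
(P_\epsilon+V)u(\,\cdot\,,\,\cdot\,,\epsilon)=\omega.
\]
By Lemma \ref{lem:baire}, $u(w,z,\epsilon)=0$ for $(w,z)\in\Delta_{\rho/2}\times\Delta_\rho$ and all these $\epsilon$.
The identity theorem in $\zeta$ shows that $u=0$ on $\Delta_{\rho/2}\times\Delta_\rho\times\Delta_\rho$.
In particular $\omega=0$, and both statements follow.
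\end{proof}

\begin{cor}\label{cor:dichotomy}
Let $\M$ satisfy a) and b). The following are equivalent:
\begin{enumerate}
\item \textup{(S1)} holds for every formally integrable elliptic operator with coefficients of class $\Cm$;
\item \textup{(S2)} holds for every such operator;
\item $\Cm$ is the class of real-analytic functions.
\end{enumerate}
\end{cor}

\begin{proof}
That (3) implies (1) and (2) is the known analytic case, see \cite{goldschmidt} and \cite{spencer}.
If (3) fails, then c) holds, and Theorem \ref{thm:main} contradicts both (1) and (2).
\end{proof}

\section{Systems with constant principal part}\label{sec:constant}

The principal symbol of \eqref{eq:L} varies from point to point, so one might hope that (S1) holds when the symbol is constant.
For smooth coefficients it does not.
The next lemma is essentially an example of Pli\'s \cite{plis}, transferred to a disc. We include a proof of the form that we need.

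\begin{lem}\label{lem:plis}
There are a non-zero $v\in\Ci_c(\C)$ and a differential operator $S$ of order at most $14$, with coefficients in $\Ci_c(\C)$, such that $\partial_{\bar w}^{16}v=Sv$.
\end{lem}

\begin{proof}
Write $w=e^{-t+i\vartheta}$, so that $\partial_t-i\partial_\vartheta=-2\bar w\partial_{\bar w}$, and let
\[
T=(\partial_t-i\partial_\vartheta)^8-t^3(i\partial_\vartheta)^7+(i\partial_\vartheta)^6.
\]
For a positive integer $j$, the equation $T(w^{-j^3}g(t))=0$ means $g^{(8)}=j^{18}(j^3t^3-1)g$.
Let $H>0$ and substitute $t=1/j+Hr/j^2$. The equation becomes
\[
\partial_r^8g=\lambda_j^8\,b(r,H/j)\,g,\qquad\lambda_j=(H^9j)^{1/8},\qquad b(r,\ell)=3r+3\ell r^2+\ell^2r^3.
\]
Put $\Phi(r,\ell)=-\int_1^rb(r',\ell)^{1/8}\dd r'$ and apply Lemma \ref{lem:wkb} at $(r,\ell)=(1,0)$.
For large $\lambda$, the equation $\partial_r^8g=\lambda^8bg$ has a solution $e^{\lambda\Phi}a$, where $a$ is holomorphic and $|a-1|\leq1/2$ for $|r-1|,|\ell|<3r_0$.
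We take $r_0$ so small that $\partial_r^2\Phi$ is bounded above by a negative constant at the real points of this set, and we fix $H=1/r_0$.

Let $t_j=1/j+H/j^2$. For large $j$, the interval $[t_{j+1},t_{j-1}]$ lies in $\{|r-1|\leq2r_0\}$. On this interval we obtain solutions of $Th_j=0$ of the form
\[
h_j=e^{-ij^3\vartheta+\psi_j(t)}a_j(t),\qquad\psi_j(t)=c_j+j^3t+\lambda_j\Phi(r,H/j),\qquad|a_j-1|\leq\frac12,
\]
with real constants $c_j$ at our disposal. Direct differentiation gives
\[
\psi_j'=j^3+O(j^{17/8}),\qquad\psi_j''\leq-cj^{33/8},\qquad\psi_{j+1}'(t_{j+1})-\psi_j'(t_j)=O(j^2).
\]
Here and below $c$ denotes positive constants independent of $j$.
Since $t_j-t_{j+1}\sim j^{-2}$, there is $j_0$ such that $\psi_j'-\psi_{j+1}'\geq cj^{17/8}$ on $[t_{j+1},t_j]$ for $j\geq j_0$.
Choose the $c_j$ so that $\psi_j=\psi_{j+1}$ at the midpoint of this interval.
Then $\psi_j-\psi_{j+1}\geq cj^{1/8}$ on its upper third, and $\psi_{j+1}-\psi_j\geq cj^{1/8}$ on its lower third.
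Summing the increments between consecutive midpoints, we also find $\psi_j\leq-cj^2$ on $[t_{j+1},t_{j-1}]$ for large $j$.

For $0<t\leq t_{j_0}$ let $v=\sum_{j\geq j_0}\chi_j(t)h_j$.
Here $\chi_j$ passes from $0$ to $1$ inside the lower third of $[t_{j+1},t_j]$, and from $1$ to $0$ inside the upper third of $[t_j,t_{j-1}]$.
We choose it so that each derivative is bounded by a power of $j$.
Any fixed derivative of $h_j$, divided by $h_j$, obeys a bound of the same kind.
The function $Tv$ is supported in the outer thirds, where the mode being cut off is $O(e^{-cj^{1/8}})$ times the other one.
Increasing $j_0$ if necessary, we can therefore write $Tv=qv$, where every derivative of $q$ is $O(j^Ce^{-cj^{1/8}})$ on $[t_{j+1},t_j]$.
So $q$ and $v$, extended by zero to $t\leq0$, are smooth.
Since $T-(2\bar w)^8\partial_{\bar w}^8$ has order at most $7$, we get
\begin{equation}\label{eq:plis8}
\partial_{\bar w}^8v=S_1v,\qquad\operatorname{ord}S_1\leq7,
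\end{equation}
with smooth coefficients, outside the disc $K=\{|w|\leq e^{-t_{j_0}}\}$.

Near $\partial K$ we have $v=h_{j_0}\neq0$.
By Sard's theorem we can extend $v$ smoothly to $K$ so that $v$ and $\nabla v$ have no common zeros there.
Near $K$, equation \eqref{eq:plis8} then holds with the first-order operator
\[
S_1=\frac{\partial_{\bar w}^8v}{|v|^2+|\nabla v|^2}\big(\bar v+\overline{\nabla v}\cdot\nabla\big).
\]
A partition of unity near $\operatorname{supp}v$ gives \eqref{eq:plis8} on all of $\C$, with compactly supported coefficients.
The lemma follows with $S=S_1^2+[\partial_{\bar w}^8,S_1]$.
\end{proof}

\begin{thm}\label{thm:constant}
There are an operator $S_0$ of order at most $14$ in the $w$-plane, with smooth coefficients, and a function $f\in\Ci(\C\times\Delta)$, holomorphic in $z$, such that the system
\[
\partial_{\bar w}^{16}u+S_0(z\partial_zu)=f,\qquad\partial_{\bar z}u=0
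\]
has no distribution solution near the origin of $\C^2$.
This system is elliptic and formally integrable, it has formal solutions at every point, and its principal part has constant coefficients.
\end{thm}

\begin{proof}
Take disjoint discs $B_j\subset\C$ that converge to the origin.
By translating and dilating in Lemma \ref{lem:plis}, we obtain non-zero $v_j\in\Ci_c(B_j)$ and operators $S_{(j)}$ of order at most $14$, with coefficients in $\Ci_c(B_j)$, such that $\partial_{\bar w}^{16}v_j=S_{(j)}v_j$.
Choose positive integers $k_1<k_2<\cdots$ growing so fast, and numbers $\eta_j>0$ decreasing so fast, that the coefficients of $S_0$ and the function $f$ given by
\[
S_0=-\sum_j\frac{1}{k_j}\,{}^tS_{(j)},\qquad f=\sum_j\eta_j\,\overline{v_j(w)}\,z^{k_j}
\]
converge in $\Ci$.
The operator $S_0z\partial_z$ has order at most $15$, so the last sentence of the theorem follows from Lemma \ref{lem:formal}.

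A solution $u$ near the origin would be smooth and holomorphic in $z$.
For large $j$, the coefficient of $z^{k_j}$ in the equation would give
\[
\big(\partial_{\bar w}^{16}-{}^tS_{(j)}\big)[u]_{k_j}=\eta_j\overline{v_j}\qquad\text{on }B_j.
\]
Multiplying by $v_j$ and integrating, we get $0=\eta_j\int|v_j|^2\dd x$, a contradiction.
\end{proof}

\end{document}
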